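\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\let\ptl=\partial
\let\Sg=\Sigma
\let\sg=\sigma
\let\eps=\varepsilon
\let\Om=\Omega
\newcommand{\rr}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\esc}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetric comparison theorems for partitions]{Isoperimetric comparison theorems for partitions of Riemannian manifolds and convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

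\subjclass[2020]{53C21, 49Q20}
\keywords{Isoperimetric partitions, multi-bubble problem, Ricci curvature, differential inequality, comparison theorems}

\begin{abstract}
We prove that the isoperimetric inequality of Bakry and Ledoux holds for partitions into any number of cells of any volumes. If a complete manifold or a convex body carries a probability density with Bakry--\'Emery Ricci curvature at least $1$, then every partition has at least the perimeter of the simplicial partition of Gauss space with the same volumes. The same is true when the interfaces are weighted by the distances of an arbitrary configuration of points in Euclidean space.

As a consequence we obtain a sharp L\'evy--Gromov inequality for equal volumes. In dimension $n+1$, if $\ric\geq n$ and $q\leq n+3$, then no partition into $q$ cells of equal volume has less normalized perimeter than the standard partition of the round sphere.
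\end{abstract}

\maketitle

\section{Introduction}

Let $\Om$ be a complete Riemannian manifold of dimension $n+1\geq 2$, or a smooth convex body in a Riemannian manifold of this dimension, endowed with a probability measure $\mu=e^{-\Psi}\vol$. The \emph{partitioning problem with $q$ cells} asks for the least total area $\sum_{i<j}A_{ij}$ of the interfaces of a partition of $\Om$ into sets $E_1,\dots,E_q$ of prescribed measures $v_1,\dots,v_q$. Here $A_{ij}$ is the area, weighted by $e^{-\Psi}$, of the common boundary of $E_i$ and $E_j$ inside $\Om$.

For $q=2$ the influence of curvature on this problem is well understood. The L\'evy--Gromov inequality \cite{Gr} says that the round sphere is the easiest space to divide among closed manifolds with $\ric\geq n$ and normalized volume. V.~Bayle and C.~Rosales \cite{BR} proved the corresponding result for convex bodies by integrating a differential inequality for the isoperimetric profile, a method which comes from \cite{BP}, \cite{SZ} and \cite{Ba}. D.~Bakry and M.~Ledoux \cite{BL} showed that Gauss space is the model under the condition $\ric_\mu:=\ric+\nabla^2\Psi\geq 1$.

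For $q\geq 3$ the model spaces themselves have been understood only recently, see the survey \cite{Mi}. After the double bubble theorem \cite{HMRR}, E.~Milman and J.~Neeman \cite{MN1} proved that the optimal partitions of Gauss space $\rr^k$, $k\geq q-1$, are the \emph{simplicial} ones, given by the Voronoi cells of $q$ equidistant points. They also solved the problem for few cells in Euclidean space and in the sphere \cite{MN2}, and a proof of Sullivan's conjecture in these two spaces has just been announced \cite{Su}. The arguments in \cite{MN1} and \cite{MN2} deform a minimizer by translations or by M\"obius transformations. The Gaussian inequality passes to uniformly log-concave measures on $\rr^k$ by Caffarelli's contraction theorem \cite{Ca}. None of these tools is at hand when we only know a lower bound on the Ricci curvature.

In this paper we show that such a bound is enough. In Theorem~\ref{th:main} we prove that, if $\ric_\mu\geq\kappa>0$, then every partition of $\Om$ satisfies
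\begin{equation}\label{eq:intro1}
\sum_{i<j}A_{ij}\geq\sqrt{\kappa}\;I_q(v_1,\dots,v_q),
\end{equation}
where $I_q(v)$ is the Gaussian perimeter of the simplicial partition with measures $v$. There is no restriction on $q$, on $v$ or on the dimension. In Theorem~\ref{th:lg} we deduce that, if $\ric\geq n$, $\mu$ is the normalized volume and $2\leq q\leq n+3$, then every partition into $q$ cells of equal volume, with union of interfaces $\Sg$, satisfies
\begin{equation}\label{eq:intro2}
\frac{\h_n(\Sg)}{\vol(\Om)}\geq\frac{\h_n(\Sg^*)}{\vol(\sph^{n+1})}.
\end{equation}
Here $\Sg^*$ corresponds to the Voronoi partition of $\sph^{n+1}$ by the $q$ vertices of a regular simplex centered at the origin. Both inequalities are sharp.

The proof goes through a stronger statement. Given points $p_1,\dots,p_q\in\rr^k$, we assign the surface tension $|p_i-p_j|$ to the interface between $E_i$ and $E_j$, and we show that
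\begin{equation}\label{eq:intro3}
\sum_{i<j}|p_i-p_j|\,A_{ij}\geq\sqrt{\kappa}\;I(v,p),
\end{equation}
where $I(v,p)$ is the maximal correlation of the measure $\sum v_i\delta_{p_i}$ with a standard Gaussian vector. A regular simplex with unit edges gives \eqref{eq:intro1}. We do not use the theorem of \cite{MN1}, whose inequality is recovered as a particular case.

Section~\ref{sec:prelim} contains the notation, the properties of $I(v,p)$ and the regularity results that we need. In Section~\ref{sec:diff} we move each interface of a minimizer with constant normal speed, as was done for two cells in \cite{BR}. Variations of this kind appear for clusters in \cite{MN1}. Their second variation contains an integral over the triple junctions which has no sign, but this integral cancels when we add over an orthonormal basis of $\rr^k$. What remains is a single differential inequality (Theorem~\ref{th:diff}). It involves the individual areas $A_{ij}$, which the profile for fixed tensions does not determine.

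The main idea, carried out in Section~\ref{sec:comp}, is to regard the tensions as variables. We minimize the quotient of the two sides of \eqref{eq:intro3} over the partition \emph{and} over the points $p_i$. Differentiation with respect to $p_i$ shows that the combinations of areas which enter the differential inequality are proportional to those of the Gaussian model. The inequality then forces the factor of proportionality to be at least $\sqrt\kappa$.

This obliges us to work with unequal tensions, which are not covered by the regularity theorems for triple junctions of L.~Simon \cite{Si} and of M.~Colombo, N.~Edelen and L.~Spolaor \cite{CES}. We prove what is needed in an appendix. The remaining singularities are handled, as in \cite{CES} and \cite{MN1}, with the estimates of A.~Naber and D.~Valtorta \cite{NV}.

Two questions are left open. We do not characterize the cases of equality. Also, for unequal volumes and equal tensions, our bound under $\ric\geq n$ is not the perimeter of the standard spherical bubble, and we do not know whether that stronger comparison holds.

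\section{Preliminaries}\label{sec:prelim}

\subsection{Partitions and their perimeter}
Let $(M^{n+1},g)$, $n\geq1$, be a connected Riemannian manifold without boundary, and $\mu=e^{-\Psi}\vol$ a probability measure with $\Psi$ smooth. We write $dA=e^{-\Psi}d\h_n$. We say that $M$ is \emph{almost complete} if there are a $1$-Lipschitz function $d:M\to(0,1]$ and a constant $C$ such that, for every $r>0$,
\begin{equation}\label{eq:ac}
\text{closed bounded subsets of }\{d\geq r\}\text{ are compact},\qquad \mu(\{d<r\})\leq Cr^3 .
\end{equation}
A complete manifold is almost complete, with $d\equiv1$. This notion will allow us to treat convex bodies and cones at the same time.

A \emph{partition} is a decomposition $E=(E_1,\dots,E_q)$ of $M$ into Borel sets of finite weighted perimeter, some of which may be null. We denote $v(E)=(\mu(E_1),\dots,\mu(E_q))$. The \emph{interface} $\Sg_{ij}$ is the intersection of the reduced boundaries of $E_i$ and $E_j$. Its unit normal pointing into $E_j$ is $N_{ij}$, its weighted area is $A_{ij}$, and $\Sg=\bigcup\Sg_{ij}$. We refer to \cite{Ma} for background. For $p=(p_1,\dots,p_q)\in(\rr^k)^q$ we put
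\[
\sg_{ij}=|p_i-p_j|,\qquad n_{ij}=\frac{p_j-p_i}{\sg_{ij}}\quad(\text{if }\sg_{ij}\neq0),\qquad \pp_p(E)=\sum_{i<j}\sg_{ij}A_{ij}.
\]
Thus $\pp_p(E)$ is the weighted total variation $\pp(u)$ of the map $u=\sum p_i1_{E_i}$, and it is lower semicontinuous in $u$. We regard $\sg$ and $N$ as functions on $\Sg$, equal to $\sg_{ij}$ and $N_{ij}$ on $\Sg_{ij}$, $i<j$.

\subsection{The Gaussian profile}
Let $\gamma$ be the standard Gaussian measure on $\rr^k$. For a probability vector $v$ we define
\[
I(v,p)=\sup\Big\{\mathbb{E}\esc{U,G}:\ U\text{ has law }\textstyle\sum v_i\delta_{p_i},\ G\text{ has law }\gamma\Big\}.
\]
This function is continuous, $1$-homogeneous in $p$, and unchanged by isometric embeddings of $\rr^k$ into another Euclidean space. We also write $I(u)=I(v(E),p)$. Clearly $I(u+u')\leq I(u)+I(u')$ and $0\leq I(u)\leq\sqrt k\,\|u\|_{L^2(\mu)}$.

\begin{lemma}\label{lem:model}
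Suppose that the $p_i$ are distinct and the $v_i$ are positive. Then there is $b\in\rr^q$ such that the polyhedra
\[
C_i=\{x\in\rr^k:\esc{p_i,x}+b_i\geq\esc{p_j,x}+b_j\text{ for all }j\}
\]
satisfy $\gamma(C_i)=v_i$. Let $A^0_{ij}$ be the Gaussian areas of their interfaces, $m_i=\int_{C_i}x\,d\gamma$, and let $L$ be the $q\times q$ matrix given by $(Lt)_i=\sum_{j\neq i}A^0_{ij}\,(t_i-t_j)/\sg_{ij}$. Then
\begin{equation}\label{eq:model}
m_i=(Lp)_i,\qquad I(v,p)=\sum_i\esc{p_i,m_i}=\sum_{i<j}\sg_{ij}A^0_{ij}.
\end{equation}
Moreover, $L$ is positive definite on $\{\sum t_i=0\}$, and $I(\cdot,p)$ is $C^2$ near $v$ with Hessian $-L^{-1}$ at $v$.
\end{lemma}

\begin{proof}
The convex function $\Phi(b)=\int\max_i(\esc{p_i,x}+b_i)\,d\gamma$ has gradient $(\gamma(C_i))_i$, and $\Phi(b)\geq\max b_i$. Hence $\Phi(b)-\esc{b,v}$ attains its minimum, and there $\gamma(C_i)=v_i$. Every coupling satisfies $\mathbb{E}\esc{U,G}\leq\Phi(b)-\esc{b,v}$, with equality if $U=p_i$ on $\{G\in C_i\}$. So
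\[
I(v,p)=\min_b\,(\Phi(b)-\esc{b,v})=\sum\esc{p_i,m_i}.
\]
The divergence theorem gives $m_i=-\sum_jA^0_{ij}n_{ij}$, and \eqref{eq:model} follows.

No three of the affine functions agree on a hyperplane, since otherwise one of the three cells would be null. Therefore the areas $A^0_{ij}$ are continuous near $b$. Increasing $b_j$ by $t$ moves the interface between $C_i$ and $C_j$ a distance $t/\sg_{ij}$, so $\Phi$ is $C^2$ near $b$ with Hessian $L$. The graph of pairs with $A^0_{ij}>0$ is connected, which gives the positivity of $L$. The last claim follows by Legendre duality.
\end{proof}

If all $\sg_{ij}=1$, the $C_i$ form a simplicial partition and $I(v,p)=I_q(v)$. For $q=2$ we get the Gaussian isoperimetric profile $I_\gamma(t)=I_2(t,1-t)$. It satisfies $I_\gamma I_\gamma''=-1$, and $I_\gamma(t)\sim t\sqrt{2\log(1/t)}$ as $t\to0$.

\subsection{Minimizers: existence and regularity}\label{sub:reg}
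Fix affinely independent points $p_1,\dots,p_q\in\rr^k$ and a function $J\in C^2(\rr^q)$. By a \emph{minimizer} we mean a partition which minimizes
\[
\pp_p(E)-J(v(E))
\]
among all partitions with $q$ cells. Minimizers exist, by local compactness in $BV$ and the finiteness of $\mu$. They satisfy $\pp_p(E)\leq\pp_p(F)+\Lambda\sum\mu(E_i\triangle F_i)$ for all $F$ and some constant $\Lambda$.

A point is \emph{regular} if in some neighborhood, up to null sets, there is only one cell, or there are two cells separated by a smooth hypersurface. The other points form the closed \emph{singular set} $S$. By a \emph{blow-up sequence} we mean the partitions $E^m$ obtained by writing $E$ in normal coordinates at $x_m$ and dilating by $1/r_m$, where $r_m\to0$ and $x_m$ stays in a compact set. The following facts are standard.

\begin{proposition}[\cite{Al}, \cite{Wh}, \cite{Le}, \cite{Ma}, \cite{Mo}]\label{prop:standard}
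Let $E$ be a minimizer.
\begin{itemize}
\item[(i)] $\h_n(\Sg\cap B(x,r))\leq Cr^n$ for small $r$, locally uniformly in $x$.
\item[(ii)] Every blow-up sequence has a subsequence which converges in $L^1_{loc}$ to a partition of $\rr^{n+1}$ that locally minimizes the Euclidean functional $\pp_p$. The varifolds of the interfaces, with multiplicity $\sg$, also converge.
\item[(iii)] If in some ball the limit consists of one cell, or of two cells separated by a hyperplane, then in every smaller ball $E^m$ eventually consists of the same cells, and the interface is a smooth graph converging to the hyperplane. In particular $\h_n(\Sg\cap S)=0$.
\item[(iv)] Let $\lambda_i=\ptl_iJ(v(E))$, and let $H=(\lambda_i-\lambda_j)/\sg_{ij}$ on $\Sg_{ij}$. Every smooth vector field $X$ with compact support satisfies
\[
\int_\Sg\sg\,\dv_\Sg X\,d\h_n=\int_\Sg\sg\,\big(H+\esc{\nabla\Psi,N}\big)\esc{X,N}\,d\h_n .
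\]
\end{itemize}
\end{proposition}

The absence of further cells in (iii) is the infiltration lemma of \cite{Wh} and \cite{Le}, which is particularly simple here. The projection onto the segment $[p_i,p_j]$ strictly shortens every other edge of the simplex. So, by the coarea formula, the other cells can be distributed between $E_i$ and $E_j$ inside a ball, saving a fixed fraction of their perimeter in that ball. The usual differential inequality for their volume shows that they are absent from the concentric ball of half the radius if their volume fraction is small. One is then left with an almost minimizing boundary.

To describe $S$ we need some terminology. A linear map $R:T_xM\to\rr^k$ is a \emph{triple map} if there is a set $T$ of three indices such that the adjoint $R^*$ is isometric on the plane spanned by $\{p_i-p_j\}_{i,j\in T}$ and vanishes on its orthogonal complement. We call $Y_R$ the partition of $T_xM$ into the three wedges
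\[
\{w:\esc{Rw,p_i}=\max_{j\in T}\esc{Rw,p_j}\},\qquad i\in T.
\]
Its interfaces are half-hyperplanes bounded by $\ker R$, with normals $\nu_{ij}=R^*n_{ij}$ and inner conormals $\tau_{ij}$. Summing cyclically over $T$ we have
\begin{equation}\label{eq:balance}
\sum\sg_{ij}\nu_{ij}=0,\qquad\sum\sg_{ij}\tau_{ij}=0 .
\end{equation}
Tensors at nearby points will be compared by parallel transport. We write $\rho=\min\{1,\dist(\cdot,S)\}$. The next result is proved in the appendix.

\begin{theorem}\label{th:structure}
The singular set of a minimizer is a disjoint union $S=\Gamma\cup S_0$, with $S_0$ closed, and there are triple maps $R_x$, $x\in\Gamma$, with the following properties. For every compact $K\subset M\setminus S_0$ there are $c,C>0$ such that
\begin{itemize}
\item[(i)] $\Gamma\cap K$ can be covered by $Cr^{1-n}$ balls of radius $r$, for all $r<1$. Moreover, $|R_x-R_{x'}|\leq C\dist(x,x')^{3/4}$ for nearby $x,x'\in\Gamma\cap K$.
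\item[(ii)] A blow-up sequence with centers $x_m\in\Gamma\cap K$, $x_m\to x$, converges to $Y_{R_x}$.
\item[(iii)] Let $w\in K$ with $0<\rho(w)\leq c$, and let $x\in\Gamma$ be a point of $S$ nearest to $w$. Then $B(w,c\rho(w))$ meets at most one interface $\Sg_{ij}$. If it does, $i$ and $j$ belong to the triple of $R_x$, and $N_{ij}$ extends to a smooth unit field $N$ on this ball with $|N-R_x^*n_{ij}|+\rho\,|\nabla N|\leq C\rho^{3/4}$.
\end{itemize}
Furthermore,
\begin{itemize}
\item[(iv)] if all $\sg_{ij}$ are rational, then for every compact $K'\subset M$ the part of $\Sg\cap K'$ within distance $r$ of $S_0$ has area $O(r^2)$.
\end{itemize}
\end{theorem}

By (i) and Proposition~\ref{prop:standard}~(i), the set $\Sg\cap K\cap\{\rho<r\}$ has area $O(r)$. Let $B=\nabla N$ be the shape operator of $\Sg\setminus S$. Using (iii) we obtain
\begin{equation}\label{eq:L2}
|B|\leq C\rho^{-1/4}\ \text{ on }(\Sg\setminus S)\cap K,\qquad \rho^{-1/4}\in L^2(\Sg\cap K).
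\end{equation}

\section{The differential inequality}\label{sec:diff}

In this section $M$ is almost complete, the points $p_i$ are affinely independent with rational distances, and $E$ is a minimizer. We would like to move $\Sg_{ij}$ with the constant normal speed $\esc{\xi,n_{ij}}$, $\xi\in\rr^k$. We shall approximate these variations by flows of smooth vector fields. First we discard $S_0$ and the ends of $M$.

\begin{lemma}\label{lem:cutoff}
There are smooth functions $\zeta_l:M\to[0,1]$ with compact support in $M\setminus S_0$ such that $\int_\Sg\big((1-\zeta_l)+|\nabla\zeta_l|^2\big)\,dA\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:ac} and the coarea formula, for some $t\in(r,2r)$ the set $\{d<t\}$ has weighted perimeter at most $Cr^2$. Comparing $E$ with the partition in which this set is given to $E_1$, we see that $\Sg\cap\{d<r\}$ has weighted area at most $Cr^2$.

Let $\chi_\eps(t)$ be $0$ for $t\leq\eps^2$, $1$ for $t\geq\eps$, and affine in $\log t$ in between. A dyadic decomposition gives $\int_\Sg|\nabla(\chi_\eps\circ d)|^2dA\leq C/|\log\eps|$. We multiply $\chi_\eps\circ d$ by a function with bounded support and small Lipschitz constant which equals $1$ on a large ball. The product has compact support. Then we multiply by $\chi_{\eps'}(\dist(\cdot,S_0))$ with $\eps'$ small, which is controlled in the same way by Theorem~\ref{th:structure}~(iv). Finally we mollify.
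\end{proof}

For a smooth vector field $X$ with compact support and flow $\phi_t$, put
\[
Q(X)=\frac{d^2}{dt^2}\Big|_{t=0}\Big(\pp_p(\phi_tE)-\sum_i\lambda_i\,\mu(\phi_tE_i)\Big).
\]
The next lemma expresses the cancellation of the junction terms.

\begin{lemma}\label{lem:second}
Let $\zeta$ be a smooth function with compact support in $M\setminus S_0$. Let $X_1,\dots,X_\ell$ be smooth vector fields such that $\sum_a\esc{X_a,w}^2=\zeta^2|w|^2$ for every tangent vector $w$. Put $f_a=\esc{X_a,N}$. Then
\begin{equation}\label{eq:second}
\sum_aQ(X_a)=\int_\Sg\sg\,\Big(\sum_a|\nabla^\Sg f_a|^2-\zeta^2\big(|B|^2+\ric_\mu(N,N)\big)\Big)\,dA .
\end{equation}
\end{lemma}

\begin{proof}
Write $\dv_\mu X=\dv X-\esc{\nabla\Psi,X}$ and $\dv_{\Sg,\mu}X=\dv_\mu X-\esc{\nabla_NX,N}$. Differentiating the Jacobians we get $Q(X)=\int_\Sg\sg\,q_X\,dA$ for a bounded function $q_X$. We first compute $q_X$ on $\Sg\setminus S$.

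Let $U$ be a small smooth domain of $\Sg\setminus S$, and let $U_t=\phi_t(U)$ have normal $N_t$ and weighted mean curvature $H_t$. Then $H_0$ is the constant $H$, and $\int_Uq_X\,dA$ is the derivative at $t=0$ of
\[
\int_{U_t}(H_t-H)\esc{X,N_t}\,dA+\int_{\ptl U_t}\iota_X\iota_{N_t}\mu ,
\]
where $\mu$ is seen as a volume form. With $f=\esc{X,N}$, the first term contributes
\[
-\int_Uf\,\big(\dv_{\Sg,\mu}\nabla^\Sg f+(|B|^2+\ric_\mu(N,N))f\big)\,dA.
\]
We pull back the second term by $\phi_t$, which preserves $X$. Its derivative is $\int_{\ptl U}\iota_X\iota_W\mu$, where
\[
W=(\dv_\mu X)N-\nabla_NX+N',\qquad N'=\tfrac{D}{dt}\big|_{t=0}N_t=-\nabla^\Sg f+BX^\top .
\]
This is the flux through $\ptl U$ of the tangent field $\esc{W,N}X^\top-fW^\top$. Since $U$ is arbitrary,
\begin{gather*}
q_X=|\nabla^\Sg f|^2-\big(|B|^2+\ric_\mu(N,N)\big)f^2+\dv_{\Sg,\mu}\big(Z_X-fBX^\top\big),\\
Z_X=(\dv_{\Sg,\mu}X)\,X^\top+f\,(\nabla_NX)^\top .
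\end{gather*}
By hypothesis $\sum f_aX_a=\zeta^2N$. Hence $\sum f_a^2=\zeta^2$ and $\sum f_aBX_a^\top=0$. The remaining field $Z=\sum Z_{X_a}$ is a continuous function of the point and of the tangent hyperplane only.

Fix $x\in\Gamma$, and let $\Pi$ be the orthogonal projection onto the plane $(\ker R_x)^\perp$. For a field $X$ let $D$ be the endomorphism $w\mapsto\Pi\nabla_wX$ of this plane. On an interface of $Y_{R_x}$ with normal $\nu$ and conormal $\tau$, the value of $Z_X$ at $x$ satisfies
\[
\esc{Z_X,\tau}=\big(\dv_\mu X-\esc{D\nu,\nu}\big)\esc{X,\tau}+\esc{X,\nu}\esc{D\nu,\tau}
=\big\langle(\dv_\mu X-\operatorname{tr}D)X+D\Pi X,\tau\big\rangle .
\]
The vector paired with $\tau$ is the same for the three interfaces. By \eqref{eq:balance} and the divergence theorem, if $Z$ is frozen at $x$, then
\begin{equation}\label{eq:frozen}
\int\sg\,\esc{Z,\nabla\chi}\,d\h_n=0\quad\text{over the interfaces of }Y_{R_x},\qquad\chi\in C^1_c(T_xM).
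\end{equation}

By Theorem~\ref{th:structure}~(i) there is, for small $r$, a function $\chi^r:M\to[0,1]$ which equals $1$ near $\Gamma\cap\operatorname{supp}\zeta$ and is a sum of at most $Cr^{1-n}$ functions $\chi_l$. Here $\chi_l$ is supported in a ball of radius $Cr$ centered on $\Gamma\cap\operatorname{supp}\zeta$, and $r|\nabla\chi_l|+r^2|\nabla^2\chi_l|\leq C$. We have
\[
\int_\Sg\sg\,(1-\chi^r)\dv_{\Sg,\mu}Z\,dA=\sum_l\int_\Sg\sg\,\esc{Z,\nabla\chi_l}\,dA .
\]
The rescaled functions $\chi_l$ form a precompact family in $C^1$. So Theorem~\ref{th:structure}~(ii), varifold convergence and \eqref{eq:frozen} show that each term on the right is $o(r^{n-1})$, uniformly in $l$. Thus the sum tends to $0$. Now we integrate $\sg(1-\chi^r)\sum q_{X_a}$ over $\Sg$ and let $r\to0$, using \eqref{eq:L2} and dominated convergence.
\end{proof}

Next we construct a field whose normal components are exactly the desired constants.

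\begin{lemma}\label{lem:R}
Let $K\subset M\setminus S_0$ be compact. In a neighborhood of $K$ there is a continuous field of linear maps $R:TM\to\rr^k$, smooth outside $\Gamma$, with operator norm $\|R\|\leq1$, such that
\[
RN_{ij}=n_{ij}\quad\text{and}\quad R^*n_{ij}=N_{ij}\qquad\text{on }\Sg_{ij}\setminus S .
\]
Moreover, there are smooth fields $R_\eps$ with $\|R_\eps\|\leq1$ and $|\nabla R_\eps|\leq C\rho^{-1/4}$, which converge to $R$ uniformly, and locally in $C^1$ outside $\Gamma$.
\end{lemma}

\begin{proof}
Cover the complement of $\Gamma$ in a neighborhood of $K$ by Whitney balls $B_l$, of radii a small multiple of $\rho$, each meeting at most one interface. Take a subordinate partition of unity with $|\nabla\varphi_l|\leq C/\rho$. Let $B_l$ be close to $\Gamma$, and let $x$ and $N$ be as in Theorem~\ref{th:structure}~(iii). We put $R^l=R_x$ if $B_l$ meets no interface, and
\[
R^l=n_{ij}\otimes N+(\mathrm{Id}-n_{ij}\otimes n_{ij})\,R_x\,(\mathrm{Id}-N\otimes N)
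\]
if it meets $\Sg_{ij}$. In the finitely many remaining balls we use the same formulas with $0$ in place of $R_x$ and any smooth unit extension of the normal.

Each $R^l$ has norm at most $1$ and satisfies the two identities, so the same holds for $R=\sum\varphi_lR^l$. The formula returns $R_x$ when $N=R_x^*n_{ij}$. Hence $|R^l-R_x|+\rho|\nabla R^l|\leq C\rho^{3/4}$. With the H\"older estimate for $R_x$, this gives $|\nabla R|\leq C\rho^{-1/4}$, and $|R(w)-R_x|\leq C\dist(w,x)^{3/4}$ for $x\in\Gamma$. In particular $R$ extends continuously to $\Gamma$.

We obtain $R_\eps$ by mollifying at scale $\eps$ in local orthonormal frames. Its gradient is controlled by that of $R$ where $\rho\geq C\eps$. Elsewhere it is controlled by the oscillation of $R$, which gives the bound $C\eps^{-1/4}$.
\end{proof}

We can now prove the main result of this section. Let $e_1,\dots,e_k$ be the standard basis of $\rr^k$.

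\begin{theorem}\label{th:diff}
Let $M$ be almost complete with $\ric_\mu\geq\kappa$. Let $p_1,\dots,p_q\in\rr^k$ be affinely independent with rational distances, and let $E$ minimize $\pp_p-J\circ v$, with $J\in C^2(\rr^q)$. Define $w^1,\dots,w^k\in\rr^q$ by $w^a_i=\sum_{j\neq i}A_{ij}\esc{n_{ij},e_a}$. Then the Hessian of $J$ at $v(E)$ satisfies
\begin{equation}\label{eq:diff}
\sum_{a=1}^kD^2J(w^a,w^a)\leq-\kappa\,\pp_p(E).
\end{equation}
\end{theorem}

\begin{proof}
Minimality gives $D^2J(w(X),w(X))\leq Q(X)$ for every smooth $X$ with compact support, where $w_i(X)=\sum_j\int_{\Sg_{ij}}\esc{X,N_{ij}}\,dA$.

Take $\zeta=\zeta_l$ from Lemma~\ref{lem:cutoff}, the fields $R_\eps$ of Lemma~\ref{lem:R} for $K=\operatorname{supp}\zeta$, a number $s\in(0,1)$, and a smooth fiberwise linear isometry $\Xi:TM\to\rr^{k'}$. The map
\[
\mathbf{X}=\big(sR_\eps,\ \Xi\,(\mathrm{Id}-s^2R_\eps^*R_\eps)^{1/2}\big):TM\longrightarrow\rr^k\times\rr^{k'}
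\]
is smooth near $K$ and isometric on each fiber. Therefore the vector fields $X_a$ dual to the components of $\zeta\mathbf{X}$ satisfy the hypothesis of Lemma~\ref{lem:second}. With $f=\zeta\mathbf{X}N$ we get
\[
\sum_aD^2J\big(w(X_a),w(X_a)\big)\leq\int_\Sg\sg\,\big(|\nabla^\Sg f|^2-\kappa\,\zeta^2\big)\,dA .
\]
Let $\eps\to0$. Since $R^*RN=N$ on $\Sg\setminus S$, the function $f$ converges on $\Sg_{ij}$ to
\[
\zeta\,\big(s\,n_{ij},\ \sqrt{1-s^2}\;\Xi N_{ij}\big).
\]
The gradients converge in $L^2$, by \eqref{eq:L2} and dominated convergence. Next let $s\to1$. By \eqref{eq:L2} again, the second component tends to zero in $H^1$. So the inequality holds with $f=\zeta_l\,n_{ij}$ on $\Sg_{ij}$, the vectors $w(X_a)$ being replaced by the corresponding integrals of the components of $f$. Letting $l\to\infty$ we obtain \eqref{eq:diff}.
\end{proof}

\section{Comparison theorems}\label{sec:comp}

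By a \emph{smooth convex body} we mean a smooth domain with compact closure whose boundary has positive semidefinite second fundamental form with respect to the inner normal. This includes the convex bodies of \cite{BR}. The function $\Psi$ is smooth up to the boundary, and only the interfaces inside the domain are counted.

\subsection{A Bakry--Ledoux type inequality for partitions}

\begin{theorem}\label{th:main}
Let $\Om$ be an almost complete manifold or a smooth convex body, of dimension $n+1\geq2$, with a probability measure $\mu=e^{-\Psi}\vol$ such that $\ric_\mu\geq\kappa>0$. Then every partition $E=(E_1,\dots,E_q)$ of $\Om$ and all points $p_1,\dots,p_q\in\rr^k$ satisfy
\begin{equation}\label{eq:main}
\sum_{i<j}|p_i-p_j|\,A_{ij}\geq\sqrt\kappa\;I(v(E),p).
\end{equation}
In particular, $\sum_{i<j}A_{ij}\geq\sqrt\kappa\,I_q(v(E))$. Equality holds for the partitions of Gauss space described in Lemma~\ref{lem:model}.
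\end{theorem}

\begin{proof}
The last assertion is \eqref{eq:model}. After scaling the metric we may assume $\kappa=1$. In the first three steps $\Om=M$ is almost complete.

\smallskip
\emph{Step 1: two cells.} Suppose that a set of measure $t$ has perimeter $A<\lambda I_\gamma(t)$, with $\lambda<1$. Then $A-\lambda I_\gamma(t)$ has a negative minimum among all sets. It is attained at a set with $0<t<1$, and $A>0$ because $M$ is connected. This set is still a minimizer if $\lambda I_\gamma$ is replaced by a smaller $C^2$ function which agrees with it near $t$. Theorem~\ref{th:diff} with $p=(0,1)$ gives $\lambda A^2/I_\gamma(t)\geq A$, a contradiction. By the coarea formula, it follows that
\begin{equation}\label{eq:scalar}
\pp(f)\geq\int_0^\infty I_\gamma\big(\mu(\{f>t\})\big)\,dt
\end{equation}
for every function $f\geq0$ with finitely many values.

\smallskip
\emph{Step 2: an extremal configuration.} Fix $q$. We may take $k=q$. Let $\lambda$ be the infimum of $\pp(u)/I(u)$ over the maps $u:M\to\rr^k$ with at most $q$ values and $I(u)>0$. Assume that $\lambda<1$. We claim that $\lambda$ is positive and is attained.

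Let $\omega(t)=\sup\{\int_C|x|\,d\gamma:\gamma(C)=t\}$. This function is increasing and concave, and $\omega(t)\sim t\sqrt{2\log(1/t)}$ as $t\to0$. Any map with values $p_i$ on sets of measures $v_i$ satisfies
\begin{equation}\label{eq:omega}
I(u)\leq\sum_i|p_i|\,\omega(v_i)\leq\int_0^\infty q\,\omega\big(\mu(\{|u|>t\})/q\big)\,dt .
\end{equation}
The quotient $q\,\omega(t/q)/I_\gamma(t)$ is bounded on $(0,1-1/q]$ and tends to $1$ as $t\to0$. We translate $u$ so that it vanishes on its largest cell. Then \eqref{eq:scalar} and \eqref{eq:omega} give $I(u)\leq C\,\pp(|u|)\leq C\,\pp(u)$, so $\lambda>0$.

Take such maps $u_m$ with $I(u_m)=1$ and $\pp(u_m)\to\lambda$. Pass to a subsequence along which the measures of the cells converge. By \eqref{eq:scalar}, the values on cells whose measure does not tend to zero remain bounded. So $\mu(\{|u_m|>a_0\})\to0$ for some $a_0>0$. Let $T$ be the nearest point projection onto the closed ball of radius $a_0$. For $a>a_0$ let $f_m=(|u_m|-a)_+$. If $|y|\geq|y'|$ and $|y|>a$, then $|Ty-Ty'|\leq\frac{2a_0}{a-a_0}|y-y'|$. Hence
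\[
\pp(Tu_m)+\pp(f_m)\leq\Big(1+\frac{2a_0}{a-a_0}\Big)\,\pp(u_m).
\]
On the other hand, \eqref{eq:omega} for $u_m-Tu_m$ and \eqref{eq:scalar} for $f_m$ give
\[
1\leq I(Tu_m)+I(u_m-Tu_m)\leq I(Tu_m)+\pp(f_m)+o(1).
\]
Along a subsequence $\pp(Tu_m)\to P_0\leq\lambda$ and $I(Tu_m)\to I_0$. Letting $m\to\infty$ and then $a\to\infty$ we find $\lambda I_0\leq P_0\leq\lambda-1+I_0$. Since $\lambda<1$, this forces $I_0\geq1$. The bounded maps $Tu_m$ subconverge in $L^2(\mu)$ to a map $u$ with at most $q$ values, $\pp(u)\leq\lambda$ and $I(u)\geq1$. This proves the claim.

From now on $q\geq2$ is the number of values of $u$. Thus $u=\sum p_i1_{E_i}$ with distinct points $p_i$ and positive measures $v_i$, and
\begin{equation}\label{eq:extremal}
\pp_{p'}(F)\geq\lambda\,I(v(F),p')\quad\text{for all }F,\ p',\qquad\pp_p(E)=\lambda\,I(v,p)>0 .
\end{equation}

\smallskip
\emph{Step 3: the contradiction.} Let $L$ and $m_i$ be given by Lemma~\ref{lem:model} for $(v,p)$, and fix $\eta>0$. There is a polynomial $J$ such that $J(v)=I(v,p)$, $J<I(\cdot,p)$ at all other probability vectors, and $D^2J(v)=-L^{-1}-\eta\,\mathrm{Id}$ on $\{\sum t_i=0\}$. It suffices to subtract $\frac\eta2|\cdot-v|^2$ and a large multiple of $|\cdot-v|^4$ from the second order Taylor polynomial.

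The points $p_i$ may be affinely dependent. We choose configurations $p^m\to p$ in $\rr^k$ which are affinely independent and have rational distances. This is possible because the edge lengths of a non-degenerate simplex can be perturbed freely. Let $E^m$ minimize $\pp_{p^m}-\lambda J\circ v$, and denote its areas by $A^m_{ij}$. Comparison with $E$ shows that the minimum is at most $o(1)$. Since $\sg^m_{ij}/\sg_{ij}\to1$, it follows from \eqref{eq:extremal} that
\[
v(E^m)\to v,\qquad\pp_{p^m}(E^m)\to\lambda\,I(v,p).
\]
We may assume that $A^m_{ij}\to\bar A_{ij}$. Applying \eqref{eq:extremal} to $E^m$ and passing to the limit we get, for every configuration $p'$,
\[
\sum_{i<j}|p'_i-p'_j|\,\bar A_{ij}\geq\lambda\,I(v,p')\geq\lambda\sum_i\esc{p'_i,m_i},
\]
with equality throughout at $p'=p$. Differentiation of the outer terms with respect to $p'_i$ yields
\begin{equation}\label{eq:key}
\sum_{j\neq i}\bar A_{ij}\,n_{ij}=-\lambda\,m_i=-\lambda\,(Lp)_i .
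\end{equation}
Let $t^a=(\esc{p_i,e_a})_i\in\rr^q$. By \eqref{eq:key}, the vectors $w^a$ associated to $E^m$ in Theorem~\ref{th:diff} converge to $-\lambda Lt^a$. So \eqref{eq:diff}, for the function $\lambda J$, gives in the limit
\[
\lambda^3\sum_a\big(\esc{Lt^a,t^a}+\eta\,|Lt^a|^2\big)\geq\lambda\,I(v,p).
\]
By \eqref{eq:model} we have $\sum_a\esc{Lt^a,t^a}=I(v,p)$. Letting $\eta\to0$ we conclude that $\lambda^2\geq1$, a contradiction.

\smallskip
\emph{Step 4: convex bodies.} Let $\Om$ be a smooth convex body with non-empty boundary. A conformal change of the metric, as small as we wish in $C^2$, makes the second fundamental form of $\ptl\Om$ positive definite. By continuity we may assume that this is the case. Then $d=\dist(\cdot,\ptl\Om)$ is smooth and concave in a collar.

Take a smooth, convex, non-increasing function $\Theta$ on $(0,\infty)$ which vanishes on $[1,\infty)$ and equals $-2\log t$ plus a constant near $0$. For small $\eps$ the function $\Theta(d/\eps)$ is smooth and convex on $\Om$. So the probability measure $\mu_\eps$ proportional to $e^{-\Theta(d/\eps)}\mu$ satisfies $\ric_{\mu_\eps}\geq1$. It makes the open manifold $\Om$ almost complete, with the function $\min\{d,1\}$. We apply \eqref{eq:main} to $\mu_\eps$ and let $\eps\to0$.
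\end{proof}

\subsection{A L\'evy--Gromov type inequality for partitions}

Let $p_1,\dots,p_q\in\rr^{n+2}$ be distinct points, and let $\sph^{n+1}_\delta\subset\rr^{n+2}$ be the sphere of radius $1/\sqrt\delta$ centered at the origin. We denote by $E^*$ the partition with cells
\[
E^*_i=\{x\in\sph^{n+1}_\delta:\esc{p_i,x}=\max_j\esc{p_j,x}\},
\]
and by $\Sg^*_{ij}$ its interfaces. When the $p_i$ are the vertices of a regular simplex, which requires $q\leq n+3$, we call $E^*$ the \emph{standard partition} into $q$ equal cells.

\begin{theorem}\label{th:lg}
Let $\Om$ be a closed connected Riemannian manifold or a smooth convex body, of dimension $n+1\geq2$, with $\ric\geq n\delta>0$. Let $E$ be a partition of $\Om$ such that $\vol(E_i)/\vol(\Om)=\vol(E_i^*)/\vol(\sph^{n+1}_\delta)$ for all $i$. Then
\begin{equation}\label{eq:lg}
\frac{\sum_{i<j}|p_i-p_j|\,\h_n(\Sg_{ij})}{\vol(\Om)}\geq\frac{\sum_{i<j}|p_i-p_j|\,\h_n(\Sg^*_{ij})}{\vol(\sph^{n+1}_\delta)} .
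\end{equation}
In particular, for $2\leq q\leq n+3$, every partition of $\Om$ into $q$ cells of equal volume has at least the normalized perimeter of the standard partition of $\sph^{n+1}_\delta$.
\end{theorem}

\begin{proof}
We may assume $\delta=1$. Let $\mu$ be the normalized volume, and put
\[
c_n=\int_0^\infty r^ne^{-r^2/2}\,dr\Big/\int_0^\infty r^{n+1}e^{-r^2/2}\,dr .
\]
We shall show that, for all partitions and all $p$,
\begin{equation}\label{eq:cone}
c_n\,\pp_p(E)\geq I(v(E),p).
\end{equation}

Suppose first that $\Om$ is closed. The cone $(0,\infty)\times\Om$ with the metric $dr^2+r^2g$ has non-negative Ricci curvature, and the Hessian of $r^2/2$ is the metric. With the probability density proportional to $e^{-r^2/2}$, its Bakry--\'Emery Ricci curvature is at least $1$. It is almost complete, with $d=\min\{r,1\}$, because $n+2\geq3$. The cones over the $E_i$ have measures $v(E)$ and interface areas $c_nA_{ij}$. So Theorem~\ref{th:main} gives \eqref{eq:cone}.

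If $\Om$ has boundary, we may again assume that it is strictly convex. We use Perelman's gluing theorem (\cite{Pe}; see \cite{RW} for arbitrary lower bounds). It states that the double of a compact manifold with $\ric>\kappa$ and strictly convex boundary carries smooth metrics with $\ric>\kappa$ which converge uniformly to the doubled metric. The doubled partition has the same normalized volumes and areas as $E$. Hence \eqref{eq:cone} follows from the closed case by letting $\kappa$ increase to $n$.

Finally, the cones over the cells of $E^*$ are the polyhedra of Lemma~\ref{lem:model} with $b=0$, once null cells are discarded. By \eqref{eq:model}, equality holds in \eqref{eq:cone} for $E^*$. This proves \eqref{eq:lg}.
\end{proof}

\begin{remark}
For $q\leq n+2$ the cells of $E^*$ are symmetric with respect to a common hyperplane. So equality in \eqref{eq:lg} is also attained in the half-sphere, which is the model space of \cite{BR}.
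\end{remark}

\subsection{A consequence for vector-valued maps}

Theorem~\ref{th:main} has a functional form. Let $\|du\|_*$ be the sum of the singular values of the differential of a map $u$ into $\rr^k$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{th:main}, let $u:\Om\to\rr^k$ be $C^1$ and constant outside a compact set, or $C^1$ up to the boundary if $\Om$ is a convex body. Then
\[
\int_\Om\|du\|_*\,d\mu\geq\sqrt\kappa\;\mathbb{E}\esc{U,G}
\]
whenever $U$ has the law of $u$ and $G$ is a standard Gaussian vector of $\rr^k$.
\end{corollary}

\begin{proof}
The number $\|du\|_*$ is the minimum of $\sum_a|\nabla\esc{u,\xi_a}|$ over the orthonormal bases $(\xi_a)$ of $\rr^k$. Divide $\Om$ into finitely many sets of finite perimeter, on each of which one basis is optimal up to $\eps$. On each set, round the coordinates $\esc{u,\xi_a}$ to translates of $\eta\mathbb{Z}$, chosen by the coarea formula so that their total variations do not increase. The resulting map has finitely many values and differs from $u$ by $O(\eta)$. Its total variation is at most $\int\|du\|_*\,d\mu+\eps+O(\eta)$. Apply \eqref{eq:main}, and let $\eta\to0$ and then $\eps\to0$.
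\end{proof}

\section{Appendix: triple junctions with unequal tensions}

Here we prove Theorem~\ref{th:structure}, with the notation of Section~\ref{sub:reg}. We follow the classical scheme of excess decay by harmonic approximation, and the linearized problem is the weighted form of the one in \cite{Si}. The excess is measured against a constant paired calibration in the sense of G.~Lawlor and F.~Morgan \cite{LM}. A similar excess, together with a bulk error like the function $\beta$ below, was used for multiphase mean curvature flow in \cite{FHLS}.

\begin{lemma}\label{lem:cones}
Suppose that a locally minimizing partition of $\rr^{n+1}$ is the product of $\rr^{n-1}$ with a partition of the plane into finitely many sectors. Then it is a single cell, a pair of half-spaces, or $Y_R$ for a triple map $R$.
\end{lemma}

\begin{proof}
The planar factor is locally minimizing. Assume that there are at least two sectors, adjacent ones having different labels. The points $p_i$ attached to consecutive sectors form a closed polygon in $\rr^k$.

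Consider a sector of angle $\vartheta<\pi$, whose sides have directions $\tau,\tau'$ and tensions $\sg,\sg'$. Let $\sg''$ be the tension between its two neighbors. Move its vertex a distance $t$ in the direction of $\sg\tau+\sg'\tau'$, and let the neighbors meet along the segment created. The perimeter changes by $t\,(\sg''-|\sg\tau+\sg'\tau'|)+o(t)$. Hence $\sg''\geq|\sg\tau+\sg'\tau'|$. By the law of cosines, the exterior angle of the polygon at the corresponding vertex is at most $\vartheta$. This is trivially true if $\vartheta\geq\pi$.

So the polygon has total curvature at most $2\pi$. By Fenchel's theorem for polygons \cite{Mn}, it is planar and convex, and its exterior angles equal the angles of the sectors. As the $p_i$ are affinely independent, it is a doubled segment or a triangle. These give the last two cases of the statement.
\end{proof}

Given a triple map $R$ on $\rr^{n+1}$, we relabel the cells so that $T=\{1,2,3\}$, and we translate the points so that $p_1=0$. We use coordinates $(z,y)\in\rr^2\times\rr^{n-1}$ with $\ker R=\{z=0\}$. For \emph{all} pairs we put $\nu=\nu_{ij}=R^*n_{ij}\in\rr^2$ on $\Sg_{ij}$. Then $|\nu_{ij}|=1$ if $i,j\in T$, and $|\nu_{ij}|<1$ otherwise, by affine independence. In all cases $1-\esc{\nu,N}$ is comparable to $|N-\nu|^2$. For a partition we define
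\[
\bar u=\sum_iR^*p_i\,1_{E_i},\qquad\beta=\max_{i\in T}\esc{R^*p_i,z}-\esc{\bar u,z}.
\]
The jump of $\bar u$ across $\Sg_{ij}$ is $\sg_{ij}\nu_{ij}$. Sums over $ij$ will run over the pairs $12$, $23$, $31$. The next lemma concerns planar slices and does not use minimality.

\begin{lemma}\label{lem:slice}
There are $c,C>0$, depending only on $p$, with the following property. Consider a partition of the disc $\Delta=\{|z|<\delta\}$. Suppose that near $\ptl\Delta$ it consists of $E_1,E_2,E_3$, arranged as in $Y_R$ and separated by three smooth arcs which cross $\ptl\Delta$ transversally at points $z_{ij}$ with $|z_{ij}-\delta\tau_{ij}|\leq c\delta$. Let $t_{ij}=\esc{\nu_{ij},z_{ij}}$ and $e=\int_{\Sg}\sg(1-\esc{\nu,N})\,d\h_1$. Then
\begin{equation}\label{eq:slice}
\Big|\sum\sg_{ij}t_{ij}\Big|^2\leq C\delta e,\qquad\int_\Delta|\beta|\,dz\leq C\delta\Big(\delta e+\sum t_{ij}^2\Big).
\end{equation}
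\end{lemma}

\begin{proof}
Both inequalities are trivial if $e>\delta$, so assume $e\leq\delta$. We have $\int_\Sg\sg\,d\h_1=e+(\dv\bar u)(\Delta)\leq C\delta$. Hence $\eta:=\int_\Sg|N-\nu|\,d\h_1$ satisfies $\eta^2\leq C\delta e$. The circulation of $\bar u$ along $\ptl\Delta$ is $\pm\sum\sg_{ij}t_{ij}$, and the curl of $\bar u$ has mass $\int_\Sg\sg|\nu\wedge N|\leq C\eta$. This proves the first inequality.

A cell $E_l$ with $l\notin T$ has perimeter at most $C\eta$, hence area at most $C\eta^2$. Now let $\{i,j,l\}=T$. On the arc of $\ptl\Delta$ occupied by $E_i$ we have $\esc{\nu_{ij},z}\leq|t_{ij}|$. So, for almost every $t>|t_{ij}|$ such that the line $\{\esc{\nu_{ij},z}=t\}$ meets $E_i$ in positive length, this line contains a point of the reduced boundary of $E_i$ where the outer normal satisfies $\esc{N,\tau_{ij}}>0$. We have $\esc{\nu_{ij},\tau_{ij}}=0$ and $\esc{\nu_{il},\tau_{ij}}<0$. By the area formula, the set of these $t$ has measure at most $\int_{\ptl^*E_i}\esc{N,\tau_{ij}}_+\leq C\eta$.

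Choose $t_0\leq|t_{ij}|+C\eta$, larger than $|t_{ij}|$, such that $E_i$ has null trace on the corresponding line. (If $\eta=0$, replace it by an arbitrarily small positive number.) The reduced boundary of $F=E_i\cap\{\esc{\nu_{ij},z}>t_0\}$ is contained in that of $E_i$, up to a null set. The vector $w=\nu_{ij}+\nu_{il}$ has positive product with $\nu_{ij}$ and $\nu_{il}$, and $\int_{\ptl^*F}\esc{N,w}=0$. Therefore $F$ has perimeter at most $C\eta$ and area at most $C\eta^2$. It follows that
\[
\int_{E_i}\esc{\nu_{ij},z}_+\,dz\leq C\delta\,(t_0^2+\eta^2).
\]
Since $\beta=\max_{j\in T\setminus\{i\}}\sg_{ij}\esc{\nu_{ij},z}_+$ on $E_i$, and $|\beta|\leq C\delta$ everywhere, the second inequality follows.
\end{proof}

Let $E$ be a minimizer. In normal coordinates at $x$, and with Euclidean areas and normals, define the \emph{excess}
\[
e(x,r,R)=r^{-n}\int_{\Sg\cap B_r}\sg\,(1-\esc{\nu,N})\,d\h_n,\qquad e(x,r)=\min_Re(x,r,R),
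\]
where $R$ ranges over the triple maps. If $q=2$ we put $e=\infty$. Let $\tilde e(x,r)=\max\{e(x,r),r^{3/2}\}$.

\begin{lemma}\label{lem:decay}
For every compact $K\subset M$ there are $\theta\in(0,1)$ and $\eps_0>0$ such that, if $x\in S\cap K$ and $\tilde e(x,r)\leq\eps_0$, then $\tilde e(x,\theta r)\leq\theta^{3/2}\,\tilde e(x,r)$.
\end{lemma}

\begin{proof}
Take $x_m\in S\cap K$ and $r_m$ with $\eps_m^2:=\tilde e(x_m,r_m)\to0$. Note that $r_m=o(\eps_m)$. We show that, for $\theta<1/16$, a subsequence satisfies
\begin{equation}\label{eq:goal}
\limsup_m\,\eps_m^{-2}\,e(x_m,\theta r_m)\leq C_0\,\theta^2,
\end{equation}
where $C_0$ depends only on $n$ and $p$. The lemma follows by contradiction once $C_0\theta^2<\theta^{3/2}$. Let $E^m$ be the blow-up sequence, with interfaces $\Sg^m$. After rotating, we may assume that the optimal map $R$ does not depend on $m$. Integrals over $\Sg^m$ are taken with respect to the Euclidean measure $\h_n$.

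\smallskip
\emph{Step 1: the limit is $Y_R$.} The limit partition has zero excess in $B_1$. So either it has only one cell there, or it involves only $E_1,E_2,E_3$ and $D\bar u=\sg\,\nu\otimes\nu\,\h_n|_\Sg$. In the second case $\bar u$ is the gradient of a convex function, which must be a maximum of affine functions with gradients $R^*p_i$, $i\in T$. The origin is a singular point of every $E^m$. By Proposition~\ref{prop:standard}~(iii), all three affine functions occur and they agree at the origin. So the limit is $Y_R$.

\smallskip
\emph{Step 2: harmonic limits.} Parametrize each interface of $Y_R$ as $\{(s\tau_{ij},y):s>0\}$. On compact subsets of $B_1\setminus\{z=0\}$, the set $\Sg^m$ eventually consists of three graphs of functions $h^m_{ij}(s,y)$ in the directions $\nu_{ij}$. These functions tend to zero in $C^1$, their Dirichlet energy is at most $C\eps_m^2$, and the graphs have mean curvature $O(r_m)$. By elliptic estimates there are constants $c^m_{ij}\to0$ such that $(h^m_{ij}-c^m_{ij})/\eps_m$ subconverges in $C^1_{loc}$ to a harmonic function $h_{ij}$ on the unit half-ball, with $\int|\nabla h_{ij}|^2\leq C(n,p)$.

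Fix $\delta\leq1/4$. For large $m$, Lemma~\ref{lem:slice} applies to almost every slice with $|y|<1/2$. Let $\Pi$ be the projection onto the $z$-plane. By the coarea formula, the integral in $y$ of the excess of the slices is at most $\int_{\Sg^m\cap B_1}\sg(|\Pi N|-\esc{\nu,N})\leq\eps_m^2$. The first inequality in \eqref{eq:slice} then gives $\sum\sg_{ij}c^m_{ij}=O(\eps_m)$.

Up to a factor, \eqref{eq:balance} is the only linear relation among the three $\nu_{ij}$. So $c^m_{ij}=\esc{\nu_{ij},a_m}+O(\eps_m)$ for some $a_m\in\rr^2$, $a_m\to0$. We move the origin to $a_m$. After passing to a subsequence and adding constants to the $h_{ij}$, we have $h^m_{ij}/\eps_m\to h_{ij}$. Using \eqref{eq:slice} in the new coordinates we get
\begin{equation}\label{eq:bulk}
\int_{|y|<1/2}\Big|\sum\sg_{ij}h_{ij}(\delta,y)\Big|^2dy\leq C\delta,\qquad
\limsup_m\,\eps_m^{-2}\int_{|z|<\delta,\,|y|<1/2}|\beta|\leq C\delta .
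\end{equation}
Here and below $C$ may depend on the sequence, but not on $\delta$. In particular $\sum\sg_{ij}h_{ij}$ has zero trace on $\{s=0,\ |y|<1/2\}$.

\smallskip
\emph{Step 3: the second boundary condition.} Let $X$ be a smooth field with compact support in $B_{3/4}$. For a constant vector $\xi$, the field $(\dv X)\xi-\nabla_\xi X$ has no divergence. Taking $\xi=R^*p_i$ on $E^m_i$ and adding, we find $\int_{\Sg^m}\sg\,\esc{(\dv X)\nu-\nabla_\nu X,N}=0$. We subtract this from the formula in Proposition~\ref{prop:standard}~(iv). As the rescaled metric is Euclidean up to $O(r_m^2)$ in $C^1$, we obtain
\begin{equation}\label{eq:first}
\Big|\int_{\Sg^m}\sg\,\Big((1-\esc{\nu,N})\dv X-\esc{\nabla_{N-\nu}X,N}\Big)\Big|\leq Cr_m^2\,\|X\|_{C^1}+Cr_m\int_{\Sg^m}|\esc{X,N}| .
\end{equation}
Divide by $\eps_m$. The part of $\Sg^m$ in $\{|z|<\delta\}$ has area at most $C\delta$ in the limit, so it contributes $O(\sqrt\delta)$ by the Cauchy--Schwarz inequality. On the rest, $(N-\nu)/\eps_m\to-\nabla h_{ij}$. Therefore
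\[
\sum\sg_{ij}\int\big\langle\nabla h_{ij},\nabla\esc{X,\nu_{ij}}\big\rangle\,ds\,dy=0 .
\]
Taking $X=\psi(|z|,y)\,\xi$ with $\xi\in\rr^2$, we see that $\sum\sg_{ij}h_{ij}\nu_{ij}$ satisfies the Neumann condition on $\{s=0\}$ in the weak sense.

The three vectors $(1,\nu_{ij})\in\rr^3$ are linearly independent. By odd and even reflection, the $h_{ij}$ are smooth up to $\{s=0\}$ in the half-ball of radius $1/2$, and $|\nabla^2h_{ij}|\leq C(n,p)$ in the half-ball of radius $1/4$. Along $\{s=0\}$ we have
\begin{equation}\label{eq:bc}
\sum\sg_{ij}h_{ij}=0,\qquad\ptl_sh_{12}=\ptl_sh_{23}=\ptl_sh_{31}.
\end{equation}

\smallskip
\emph{Step 4: the excess does not concentrate on the axis.} Let $\psi\geq0$ be smooth with compact support. On each cell $\beta$ is $1$-homogeneous in $z$. Applying the divergence theorem to $\beta\psi z$ on every cell we get
\[
\int_{\Sg^m}\sg\,\psi\,\esc{\nu,z}\esc{N,z}=\int\beta\,\big(3\psi+\esc{z,\nabla\psi}\big).
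\]
We have $2\esc{\nu,z}\esc{N,z}\geq\esc{N,z}^2-|z|^2|N-\nu|^2$. With a suitable $\psi$ and \eqref{eq:bulk} for $2\delta$, it follows that
\begin{equation}\label{eq:height}
\limsup_m\,\eps_m^{-2}\int_{\Sg^m\cap\{|z|<\delta,\,|y|<1/4\}}\esc{N,z}^2\leq C\delta .
\end{equation}

Now take $\psi=\chi(|z|/\delta)\,\chi(4|y|)$, where $\chi\geq0$ is smooth, equals $1$ on $[0,1/2]$ and is supported in $[0,1)$. We use $X=\psi z$ in \eqref{eq:first}. The right side is $o(\eps_m^2)$ by \eqref{eq:height}, and so
\[
\int_{\Sg^m}\sg\psi\,\big(2-\esc{\nu,N}-|\Pi N|^2\big)
=\int_{\Sg^m}\sg\,\Big(\esc{N,z}\esc{N-\nu,\nabla\psi}-(1-\esc{\nu,N})\esc{z,\nabla\psi}\Big)+o(\eps_m^2).
\]
The integrand on the left is at least $\sg\psi(1-\esc{\nu,N})$. Divide by $\eps_m^2$. The term containing $\nabla_y\psi$ is $O(\sqrt\delta)$ in the limit, by \eqref{eq:height}. The terms containing $\nabla_z\psi$ are supported where $\Sg^m$ consists of graphs, and they converge to
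\[
-\sum\sg_{ij}\int\Big((h_{ij}-s\,\ptl_sh_{ij})\,\ptl_sh_{ij}+\tfrac s2\,|\nabla h_{ij}|^2\Big)\,\ptl_s\psi\;ds\,dy .
\]
This is $O(\delta)$, because $\sum\sg_{ij}h_{ij}\ptl_sh_{ij}$ vanishes on $\{s=0\}$ by \eqref{eq:bc}. We conclude that
\begin{equation}\label{eq:nonconc}
\limsup_m\,\eps_m^{-2}\int_{\Sg^m\cap\{|z|<\delta/2,\,|y|<1/8\}}\sg\,(1-\esc{\nu,N})\leq C\sqrt\delta .
\end{equation}

\smallskip
\emph{Step 5: conclusion.} The same rotation by a right angle takes $\nu_{ij}$ to $\tau_{ij}$ for the three cyclic pairs. By \eqref{eq:bc}, the numbers $\ptl_sh_{ij}(0)$ coincide and $\sum\sg_{ij}\nabla_yh_{ij}(0)=0$. Hence there is a skew-symmetric endomorphism $W$ of $\rr^{n+1}$ with $W\nu_{ij}=-\nabla h_{ij}(0)$ for these pairs.

Consider the triple maps $R_m=R\exp(-\eps_mW)$. They satisfy $R_m^*n_{ij}=\nu_{ij}-\eps_m\nabla h_{ij}(0)+O(\eps_m^2)$. On every interface, the integrand of the excess for $R_m$ is at most $C(1-\esc{\nu,N}+\eps_m^2)$. We use \eqref{eq:nonconc} near the axis and the $C^1$ convergence away from it, and we let $\delta\to0$. Since $a_m\to0$, we get
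\[
\limsup_m\,\eps_m^{-2}\,e(x_m,\theta r_m,R_m)\leq\theta^{-n}\sum\frac{\sg_{ij}}2\int_{B_{2\theta}\cap\{s>0\}}|\nabla h_{ij}-\nabla h_{ij}(0)|^2\leq C_0\,\theta^2 .
\]
This is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
Let $\Gamma$ be the set of $x\in S$ with $\liminf_{r\to0}e(x,r)=0$, and let $S_0=S\setminus\Gamma$. If $\dist(x,x')\leq r/4$, then $e(x',r/2,R)\leq C\,(e(x,r,R)+r^2)$. Iterating Lemma~\ref{lem:decay} we see that every $x\in S$ with $\tilde e(x,r)$ sufficiently small has a neighborhood in $S$ on which $e(x',s)\leq Cs^{3/2}$ for all small $s$. Thus $\Gamma$ is open in $S$, and this estimate is locally uniform on $\Gamma$.

By Step 1 of the preceding proof, blow-ups with vanishing excess centered at singular points converge to a partition $Y_R$. So, for small $s$, each of the three main interfaces has area at least $cs^n$ in $B(x',s)$. Consequently, the optimal maps for two such balls of radii comparable to $s$, one contained in the other, have the same triple and differ by $O(s^{3/4})$. They converge as $s\to0$ to triple maps $R_{x'}$ which satisfy the H\"older estimate in (i), and
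\[
e(x',s,R_{x'})\leq Cs^{3/2}.
\]
Step 1 now gives (ii).

By (ii) and Proposition~\ref{prop:standard}~(iii), the direction joining two nearby points $x,x'\in\Gamma$ makes a small angle with $\ker R_x$. Hence $\Gamma$ is locally contained in a Lipschitz graph over an $(n-1)$-plane, which completes (i). For the same reason, in the situation of (iii), the partition in $B(x,2\rho(w))$ consists of three graphs over the interfaces of $Y_{R_x}$ outside a thin tube around $\ker R_x$.

We must check that $w$ stays away from this tube. Otherwise there would be a blow-up sequence converging to some $Y_R$ and having no singular points in a fixed ball centered on the axis. A generic small disc transversal to the axis in that ball would meet the interfaces in a compact one-dimensional manifold with exactly three boundary points, which is impossible. Thus $B(w,c\rho(w))$ meets at most one of the graphs. Its slope has mean square $O(\rho^{3/2})$ and it has constant weighted mean curvature. Interior elliptic estimates give (iii).

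It remains to prove (iv). A multiple of the varifold of $\Sg$ with multiplicity $\sg$ is integral, and it has locally bounded mean curvature by Proposition~\ref{prop:standard}~(iv). Call a ball \emph{$\eps$-cylindrical} if, after rescaling, this varifold is $\eps$-close in it to a cone with vertex at the center which is invariant under the translations of an $(n-1)$-plane. The theorem of Naber and Valtorta \cite[Theorems 1.3 and 1.4]{NV} states that, for $n\geq2$, the set of points of a compact set at which no ball of radius less than $r_0$ is $\eps$-cylindrical has $r$-neighborhoods of volume $O(r^3)$. For $n=1$ that set is empty, by the existence of tangent cones.

We claim that, for some $\eps$ and $r_0$, that set contains the points of $S_0$ in the given compact set. If not, there is a blow-up sequence centered at points $x_m\in S_0$ whose limit is, in $B_1$, a cone as in Lemma~\ref{lem:cones}. Since the $x_m$ are singular, this cone is some $Y_R$. Then $\tilde e(x_m,r_m/2)\to0$, and so $x_m\in\Gamma$ for large $m$, a contradiction. Hence $S_0$ is locally covered by $O(r^{2-n})$ balls of radius $r$, and (iv) follows from Proposition~\ref{prop:standard}~(i).
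\end{proof}

\end{document}
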